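\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\m}{\mathfrak m}
\newcommand{\sG}{\mathsf G}\newcommand{\rbar}{\bar r}\newcommand{\Fl}{\mathcal F\ell}\newcommand{\CO}{\mathcal C_{\cO}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\PGSp}{PGSp}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{subsection}
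\newtheorem{theorem}[equation]{Theorem}\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}\newtheorem{remark}[equation]{Remark}

\title{Locality of $p$-adic Hecke eigenspaces for $\GSp_4$\\ and for Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\rbar:G_\Q\to\GSp_4(\overline\F_p)$ be a representation with large image which occurs in the cohomology of a Siegel threefold. We prove that the representation of $\GSp_4(\Q_p)$ which completed cohomology attaches to a lift of $\rbar$ depends only on the restrictions of that lift at $p$ and at the primes dividing the level. This holds integrally and with no hypothesis on $\rbar$ at $p$, for coefficient fields of ramification index less than $p-1$. In particular, the fibres of the patched module over such fields are independent of the patching variables and of the Taylor--Wiles primes. Under standard axioms, we prove the same for proper Shimura varieties of abelian type and for Siegel varieties of any genus.
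\end{abstract}

\section{Introduction}

Let $r$ be a Galois representation, with $p$-adic or $p$-power torsion coefficients, which occurs in the completed cohomology of a Shimura variety for a group $\sG$. Its multiplicity space is a representation $\Pi(r)$ of $\sG(\Q_p)$. For modular curves, Emerton \cite{Eme} identified $\Pi(r)$ in terms of the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$. For other groups one would like to use $\Pi(r)$ to \emph{define} such a correspondence. This raises two questions: whether $\Pi(r)$ determines $r|_{G_{\Q_p}}$, and whether it is determined by local data.

The first question has been answered in many cases; see \cite{BD,Sch,LLHMPQ} for general linear groups. Enns and Lee \cite{EL} answered it for a definite form of $\GSp_4$, when $\rbar$ is ordinary and generic at $p$. They also point out that the second question, that of \emph{locality}, is tied to the very existence of a correspondence, and that it had been settled only for $\GL_2(\Q_p)$. In that case the proofs in \cite{Eme,CEG2} start from a correspondence which is already known. Elsewhere, various invariants of $\Pi(r)$ have been shown to be local, such as lattices in tame types \cite{EGS}, diagrams \cite{DL} and $(\varphi,\Gamma)$-modules \cite{BHHMS}. See \cite{BHK} for a recent discussion of the problem for $\GL_2$.

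Locality has two parts. One must show that $\Pi(r)$ does not change when the residual representation $\rbar$ is replaced by another globalization, and that it does not change when $r$ moves among the lifts of $\rbar$ with given local restrictions. The second part contains the expectation of \cite[\S6]{CEG} that the patching variables have no effect on the fibres of the patched module $M_\infty$. This article proves the second part, under a bound on the ramification of the coefficients. The argument is uniform in the group, and it uses no $p$-adic Hodge theory at $p$ and no representation theory of $\sG(\Q_p)$.

The main idea is to construct a $\sG(\Q_p)$-equivariant connection on completed homology along the fibres of the map from global to local deformation space. The obstruction to differentiating along a tangent vector $t$ is an extension class of $\sG(\Q_p)$-representations. We compute it with the equivariant Chern class of the canonical bundle. That class gives an element $\gamma$ of a global Galois cohomology group $H^1$, and the local pairings of $\gamma$ with $t$ sum to zero by class field theory. At primes of good reduction the pairing vanishes. At Taylor--Wiles primes we evaluate it with the Hodge--Tate period map, and these terms add up to a unit multiple of the obstruction. Hence the obstruction vanishes as soon as $t$ is trivial at the remaining primes.

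To state the result for $\GSp_4$, let $p\geq7$ and let $L/\Q_p$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$, residue field $\F$ and ramification index $e$. Put $G=\PGSp_4(\Q_p)$. Fix a tame level $K^p\subset\PGSp_4(\A_f^p)$, hyperspecial outside a finite set $S\ni p$, and let $\widetilde H^3$ denote the completed cohomology of the Siegel threefold of that tame level. Let $\rbar:G_\Q\to\GSp_4(\F)$ occur in $\widetilde H^3$, with maximal ideal $\m$, and assume that $\rbar(G_{\Q(\zeta_{p^\infty})})$ is enormous (\S\ref{sec:siegel}); for example, it could be $\Sp_4(\F_p)$. All lifts have the same similitude character as the cohomology. For a lift $r$ to an artinian ring which is unramified outside $S$, set
\[
\Pi(r)=\Hom_{\cO[G_\Q]}\bigl(r,\widetilde H^3(L/\cO)_\m\bigr).
\]

\begin{theorem*}[Theorem \ref{thm:main}]
Suppose that $e<p-1$. For each tuple $\rho=(\rho_\ell)_{\ell\in S}$ of deformations of the $\rbar|_{G_{\Q_\ell}}$ to $\cO$, there is a compact $\cO[G]$-module $M(\rho)$ with the following properties.
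\begin{enumerate}
\item[(1)] If $r$ is a lift of $\rbar$ to $\cO/\varpi^k$, unramified outside $S$ and restricting to $\rho$ modulo $\varpi^k$, then $\Pi(r)^\vee\cong M(\rho)/\varpi^k$.
\item[(2)] If $r$ is a lift of $\rbar$ to $\cO$, unramified outside $S$ and restricting to $\rho$, then
\[
\Hom_{\cO[G_\Q]}\bigl(r,\widetilde H^3(\cO)_\m\bigr)\cong\Hom^{\mathrm{cts}}_\cO(M(\rho),\cO).
\]
\item[(3)] The fibre of any patched module for $\rbar$ at any $\cO$-point above $\rho$ is isomorphic to $M(\rho)$.
\end{enumerate}
For arbitrary $e$, properties (2) and (3) hold after inverting $p$ provided that $\Pi(\rbar)$ has finite length.
\end{theorem*}

When $S=\{p\}$, the assignment $\rho\mapsto M(\rho)$ is a $p$-adic Langlands correspondence on the deformations of $\rbar|_{G_{\Q_p}}$ which satisfies local-global compatibility. The theorem falls short of full locality in two ways. We do not prove that $M(\rho)$ is independent of $\rbar$, and for $e\geq p-1$ the result is conditional. We also make no claim that $M(\rho)[1/p]$ is nonzero for every $\rho$. Finally, the proof needs a Galois action on cohomology, so we work with Shimura varieties in place of the definite group of \cite{EL}.

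The article is organized as follows. In \S\ref{sec:galois} we set up the Galois deformation theory, and construct global lifts with prescribed local restrictions by the method of Ramakrishna \cite{Ram}. In \S\ref{sec:abstract} we prove an abstract locality theorem (Theorem \ref{thm:abstract}) from three axioms \textbf{(CC1)}--\textbf{(CC3)} on completed cohomology. It compares any two lifts which are congruent modulo an ideal with nilpotent divided powers. The geometric input is Proposition \ref{prop:local}, which relies on the Igusa stacks of \cite{DHKZ}, and the connection is constructed in Proposition \ref{prop:connection}. In \S\ref{sec:patching} we pass to $p$-adic coefficients and verify the axioms for Siegel threefolds.

Several earlier ideas lie behind the argument. Pairing a geometric class against the tangent space of a deformation ring goes back to Flach \cite{Fla}. The cup products which appear at Taylor--Wiles primes are versions of the derived Hecke operators of Venkatesh and Harris--Venkatesh \cite{Ven,HV}. In the geometric Langlands program, a connection on a multiplicity space over the stack of local systems is used by Gaitsgory and Raskin \cite{GR}.

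\subsection{Notation and preliminaries}\label{sec:notation}

The prime $p$ is odd, and $L,\cO,\varpi,\F,e$ are as above. We assume that $\F$ is large enough for every semisimple element in the image of $\rbar$ to be split; this can be arranged without changing $e$. Let $\CO$ be the category of artinian local $\cO$-algebras with residue field $\F$. Pontryagin duals are written $(-)^\vee$, and $\Art$ is the local reciprocity map. All $\Ext$ groups are taken in categories of smooth representations.

An ideal $I\subset\m_A$ of $A\in\CO$ has \emph{nilpotent divided powers} if it has a divided power structure with $I^{[h]}=0$ for some $h$. In that case $\exp$ and $\log$ are inverse isomorphisms between $I$ and $1+I$. Examples are any $I$ with $I^p=0$, the ideal $(p)\subset\cO/\varpi^k$, and the ideal $(\varpi)\subset\cO/\varpi^k$ when $e<p-1$.

Let $(\sG,X)$ be a Shimura datum of abelian type with $\sG$ adjoint and $\Q$-simple. Write $E$ for the reflex field, $d$ for the dimension, and $\Sh$ for the Shimura variety at infinite level. We assume that the Shimura varieties are proper or that $\sG=\PGSp_{2g}$; this is used only in Lemma \ref{lem:unramified}. Put $G=\sG(\Q_p)$. Fix $K^p=\prod_{\ell\neq p}K_\ell$ and a finite set $S\ni p$ outside which $K_\ell$ is hyperspecial.

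\section{Galois deformations}\label{sec:galois}

\subsection{Taylor--Wiles lifts}

Let $F/\Q$ be the smallest Galois extension over which $\sG$ is an inner form of a split group; it contains $E$. Let $\widehat G$ be the dual group. A \emph{parameter} over $A$ is a continuous homomorphism $r$ from $G_\Q$ to the $A$-points of the $C$-group $\widehat G\rtimes(\mathbb G_m\times\Gal(F/\Q))$, with the standard projection to the second factor. It gives an adjoint representation $\ad r$ on the Lie algebra of $\widehat G$. It also gives a representation $V(r)$ of $G_E$, on the minuscule representation of $\widehat G$ attached to $X$. For $\sG=\PGSp_4$, a parameter is a $\GSp_4$-valued representation with fixed similitude character, and $V(r)$ is its underlying four-dimensional representation. A \emph{deformation} is a lift up to conjugation by $\ker(\widehat G(A)\to\widehat G(\F))$.

Suppose that $\ell\notin S$ splits completely in $F$. Then $\sG_{\Q_\ell}$ is split, and we choose a Borel subgroup $B=TN$. Each place $v\mid\ell$ of $E$ has $E_v=\Q_\ell$ and determines a Weyl orbit $\Omega_v\subset X_*(T)$ of minuscule cocharacters. These are the weights of $V$ at $v$. The two sign conventions for the Hodge cocharacter exchange $V$ with its dual and $\Omega_v$ with $-\Omega_v$; we use the one which makes Lemma \ref{lem:congruence} hold as stated. For $\lambda\in\Omega_v$, let $\lambda^\sharp\in X^*(T)$ be the sum of the $d$ roots $\alpha$ with $\langle\alpha,\lambda\rangle=1$.

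\begin{lemma}\label{lem:index}
The endomorphism $\sum_{v\mid\ell}\sum_{\lambda\in\Omega_v}\lambda\circ\lambda^\sharp$ of $T$ is multiplication by the integer
\[
n=[E:\Q]\cdot d\cdot\dim V/\dim T.
\]
\end{lemma}
\begin{proof}
It commutes with the Weyl group, so it is a scalar on the cocharacters of each geometric simple factor. The $\Omega_v$ form an orbit for the action of $\Gal(F/\Q)$ on the based root datum. That action is transitive on the simple factors, so the scalars agree. Now take the trace, using $\langle\lambda^\sharp,\lambda\rangle=d$.
\end{proof}

Fix a parameter $\rbar$ over $\F$ which is unramified outside $S$, and put $\overline V=V(\rbar)$.

\begin{definition}
A \emph{Taylor--Wiles prime} is a prime $\ell\notin S$, split in $F(\zeta_p)$, such that $\rbar(\Frob_\ell)$ is regular semisimple and $\Frob_v$ has distinct eigenvalues on $\overline V$ for every $v\mid\ell$. A \emph{Taylor--Wiles datum} is a pair $(Q,\Lambda)$, where $\Lambda=\cO/p^m$ and $Q$ is a finite set of Taylor--Wiles primes congruent to $1$ modulo $p^m$. A \emph{Taylor--Wiles lift} over $A\in\CO$ is a lift of $\rbar$ which, outside $S$, ramifies only at Taylor--Wiles primes $\ell$ with $\ell=1$ in $A$.
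\end{definition}

For each Taylor--Wiles prime we fix a conjugate of $\rbar(\Frob_\ell)$ in the dual torus, that is, an unramified character $\bar\chi_\ell$ of $T(\Q_\ell)$. If $\ell=1$ in $A$, then every lift of $\rbar|_{G_{\Q_\ell}}$ to $A$ is conjugate into the dual torus. Its deformations therefore correspond to characters $\chi:T(\Q_\ell)\to A^\times$ lifting $\bar\chi_\ell$, and
\begin{equation}\label{eq:weights}
V(r)|_{G_{E_v}}=\bigoplus_{\lambda\in\Omega_v}\chi\circ\lambda\circ\Art^{-1}.
\end{equation}
We will often use that $T(\Q_\ell)/p^m$ is a free $\Z/p^m$-module when $\ell\equiv1\bmod p^m$.

Given $(Q,\Lambda)$, put $T_Q=\prod_{\ell\in Q}T(\Q_\ell)$ and $N_Q=\prod_{\ell\in Q}N(\Q_\ell)$.

\begin{definition}\label{def:suitable}
We call $\rbar$ \emph{suitable} if it satisfies the following conditions.
\begin{itemize}
\item[\textbf{(A1)}] $H^0(G_\Q,\ad\rbar)=0$ and $\Hom_{G_E}(\overline V,\overline V(1))=0$.
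\item[\textbf{(A2)}] For every $m$, each nonzero class in $H^1(G_\Q,\ad\rbar)$ or $H^1(G_\Q,(\ad\rbar)^*(1))$ has nonzero restriction at infinitely many Taylor--Wiles primes congruent to $1$ modulo $p^m$.
\item[\textbf{(A3)}] $p\nmid n$.
\end{itemize}
\end{definition}

Until \S\ref{sec:siegel} we assume that $\rbar$ is suitable. By \textbf{(A1)}, the deformations of $\rbar$ to $\Lambda$-algebras which are unramified outside $S\cup Q$ have a universal ring $R_Q$. Write $r_Q$ for the universal deformation and $\chi_Q:T_Q\to R_Q^\times$ for the resulting character. We usually omit $\Lambda$ from the notation.

\subsection{Adding Taylor--Wiles primes}

\begin{lemma}\label{lem:generation}
Any Taylor--Wiles datum $(Q,\Lambda)$ can be enlarged so that $\chi_Q(T_Q)$ generates $R_Q$ as a topological $\Lambda$-algebra.
\end{lemma}
\begin{proof}
By \textbf{(A2)} we can arrange that the finite group $H^1(G_{\Q,S},\ad\rbar)$ injects into $\bigoplus_{\ell\in Q}H^1(G_{\Q_\ell},\ad\rbar)$. A deformation to $\F[\epsilon]$ along which $\chi_Q$ is constant is trivial at $Q$. It is then unramified at $Q$, and hence trivial.
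\end{proof}

\begin{lemma}\label{lem:lifting}
Let $D\to D_0$ be a surjection in $\CO$, and let $Q$ be a finite set of Taylor--Wiles primes equal to $1$ in $D$. Let $r_0$ be a lift of $\rbar$ to $D_0$, unramified outside $\Sigma=S\cup Q$. For each $\ell\in\Sigma$ let $\rho_\ell$ be a lift of $r_0|_{G_{\Q_\ell}}$ to $D$. Then $r_0$ lifts to a Taylor--Wiles lift over $D$ whose restriction at each $\ell\in\Sigma$ is conjugate to $\rho_\ell$ under $\ker(\widehat G(D)\to\widehat G(D_0))$.
\end{lemma}
\begin{proof}
Choose $m$ such that $p^m$ kills both $D$ and $1+\m_D$. By \textbf{(A2)} there is a finite set $Q'$ of Taylor--Wiles primes, disjoint from $\Sigma$ and congruent to $1$ modulo $p^m$, such that no nonzero class in $H^1(G_{\Q,\Sigma},(\ad\rbar)^*(1))$ is trivial at all of $Q'$. The same is then true of $H^1(G_{\Q,\Sigma\cup Q'},(\ad\rbar)^*(1))$. By Poitou--Tate duality, $H^2(G_{\Q,\Sigma\cup Q'},\ad\rbar)$ injects into the sum of the local groups, and $H^1(G_{\Q,\Sigma\cup Q'},\ad\rbar)$ surjects onto $\bigoplus_{\ell\in\Sigma}H^1(G_{\Q_\ell},\ad\rbar)$.

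Factor $D\to D_0$ into small extensions and lift through them one at a time. At $\ell\in\Sigma$ a local lift is supplied by a conjugate of $\rho_\ell$. At $\ell\in Q'$ one exists because $T(\Q_\ell)/p^m$ is free. So the global obstruction vanishes, and the surjectivity lets us correct the lift at $\Sigma$.
\end{proof}

\section{Abstract locality}\label{sec:abstract}

\subsection{Axioms for completed cohomology}

Let $(Q,\Lambda)$ be a Taylor--Wiles datum, and let $\Sigma\supset S\cup Q$ be a finite set of primes. Let $\m$ be the maximal ideal attached to $\rbar$ in the spherical Hecke algebra away from $\Sigma$. We regard $R\Gamma(\Sh_{\overline E},\Lambda)$ as an object of the bounded below derived category of smooth $\Lambda[\sG(\A_f)\times G_E]$-modules, and apply the following three functors to it:
\begin{enumerate}
\item[(a)] derived invariants under $\prod_{\ell\notin Q\cup\{p\}}K_\ell$, with values in complexes of Hecke modules;
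\item[(b)] coinvariants under $N_Q$, which are exact;
\item[(c)] localization at $\m$, and at the maximal ideal of $\Lambda[T_Q]$ given by the $\bar\chi_\ell$.
\end{enumerate}
The result is a complex $C_Q$ of smooth representations of $\cH\times G_E$, where $\cH=G\times T_Q$. We impose the following axioms for every $(Q,\Lambda)$.
\begin{itemize}
\item[\textbf{(CC1)}] $C_Q$ has cohomology only in degree $d$, and $H_Q=H^d(C_Q)$ does not change when $\Sigma$ is enlarged.
\item[\textbf{(CC2)}] $H_Q\cong V(r_Q)\otimes_{R_Q}\Pi_Q$, where $\Pi_Q$ is a discrete $R_Q$-module with an admissible smooth action of $G$, and $T_Q$ acts through $\chi_Q$.
\item[\textbf{(CC3)}] The $R_Q[G]$-modules $M_Q=\Pi_Q^\vee$ are compatible with reduction of $\Lambda$, and $M_{Q'}\otimes_{R_{Q'}}R_Q\cong M_Q$ for $Q\subset Q'$.
\end{itemize}
These are the usual inputs for patching completed cohomology. We assume them until \S\ref{sec:siegel}.

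\begin{definition}
Let $r$ be a Taylor--Wiles lift over $A$. Choose $(Q,\Lambda)$ such that $r$ is classified by a map $R_Q\to A$, and set $M(r)=M_Q\otimes_{R_Q}A$.
\end{definition}

By \textbf{(CC3)}, the compact $A[G]$-module $M(r)$ is independent of this choice up to isomorphism. Its formation commutes with base change in $A$.

\subsection{The Chern class of the canonical bundle}

The canonical bundle $\omega$ of $\Sh$ is $\sG(\A_f)$-equivariant. The Kummer sequence gives it an equivariant Chern class, and cup product with this class is a morphism $R\Gamma(\Sh_{\overline E},\Lambda)\to R\Gamma(\Sh_{\overline E},\Lambda)(1)[2]$ in the derived category above. Applying (a)--(c) and using \textbf{(CC1)}, we obtain
\[
c\in\Ext^2_{\cH\times G_E}(H_Q,H_Q(1)).
\]
In this subsection we compute the restrictions of $c$ at the places outside $S$.

\begin{lemma}\label{lem:unramified}
Let $v$ be a place of $E$ above a prime $\ell\notin S\cup Q$. The restriction of $c$ to $\cH\times G_{E_v}$ is inflated from $\cH\times\Gal(E_v^{\mathrm{ur}}/E_v)$.
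\end{lemma}
\begin{proof}
We may assume that $\ell\in\Sigma$. The tower $\Sh/K_\ell$ has a smooth $\sG(\A_f^\ell)$-equivariant model over $\cO_{E_v}$ \cite{Kis,KM}, and $\omega$ extends to it equivariantly. The cohomology of this model over $\cO_{E_v^{\mathrm{ur}}}$ maps isomorphically to that of its geometric generic fibre. In the proper case this is smooth and proper base change. In the Siegel case it follows from the existence of smooth compactifications with normal crossings boundary \cite{FC}. So $C_Q$ and $c$ can be constructed from the integral model.
\end{proof}

Now let $v\mid\ell$ with $\ell\in Q$, and let $W_v$ be the Weil group of $E_v=\Q_\ell$. Consider the Hodge--Tate period map $\pi_{\mathrm{HT}}:\Sh^\diamond\to\Fl$ at the prime $\ell$. It is $\sG(\A_f)$-equivariant, with $\sG(\A_f^\ell)$ acting trivially on the flag variety $\Fl$. We use two of its properties.
\begin{itemize}
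\item[\textbf{(HT1)}] There is an equivariant isomorphism $\omega\cong\pi_{\mathrm{HT}}^*\mathcal L$ over $E_v$, where $\mathcal L$ is an $\ell$-adic Tate twist of the anticanonical bundle of $\Fl$ (\cite[\S2]{CS}, \cite[\S4.4]{BP}, \cite[\S4]{RC}).
\item[\textbf{(HT2)}] At sufficiently small level away from $\ell$, the map $\pi_{\mathrm{HT}}$ is the pullback of a map from an Igusa stack to $\Bun_\sG$ along the Beauville--Laszlo map $\Fl\to\Bun_\sG$. This is compatible with Weil descent to $\Div^1$ (\cite[Theorem I and \S5]{DHKZ}).
\end{itemize}

Let $\mathcal A=R\pi_{\mathrm{HT}*}\Lambda$, formed on the quotient stacks by $\sG(\A_f)$. Then $R\Gamma(\Sh_{\overline E},\Lambda)$ is the geometric cohomology of $\Fl$ with coefficients in $\mathcal A$. The $B$-orbits $\Fl_\lambda$ in $\Fl$ are indexed by $\lambda\in\Omega_v$. By excision, this complex has a finite filtration, equivariant for $B(\Q_\ell)\times\sG(\A_f^\ell)\times G_{E_v}$, with graded pieces $R\Gamma_c(\Fl_\lambda,\mathcal A)$. Applying (a)--(c) gives a filtration of $C_Q$ with graded pieces $C_{Q,\lambda}$.

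The next lemma is the minuscule case of the familiar compatibility between Hecke operators and constant terms. For the formalism on $\Bun_B$, see \cite{GHW,HHS}.

\begin{lemma}\label{lem:congruence}
An element $w\in W_v$ acts on the cohomology of $C_{Q,\lambda}$ as $\lambda(\Art^{-1}w)\in T(\Q_\ell)$.
\end{lemma}
\begin{proof}
It suffices to prove this for the $N(\Q_\ell)$-coinvariants of $R\Gamma_c(\Fl_\lambda,\mathcal A)$ at a small finite level away from $\ell$. The map $[\Fl/\sG(\Q_\ell)]\to\Bun_\sG$ is cohomologically smooth. By \textbf{(HT2)} and smooth base change, $\mathcal A$ is therefore the pullback of a sheaf $\mathcal F$ on $\Bun_\sG$.

Over $\Div^1$, the stack $[\Fl_\lambda/B(\Q_\ell)]$ classifies modifications $\mathcal P_0\dashrightarrow\mathcal P$ of $B$-bundles on the Fargues--Fontaine curve, where $\mathcal P_0$ is pointwise trivial and the modification lies in the given cell. Remembering the leg, the $T$-bundle of $\mathcal P_0$, and $\mathcal P$ defines a map
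\[
[\Fl_\lambda/B(\Q_\ell)]\longrightarrow\bigl(\Div^1\times[*/T(\Q_\ell)]\bigr)\times_{\Bun_T}\Bun_B .
\]
A $B$-bundle whose $T$-bundle is pointwise trivial is itself pointwise trivial, because the structure sheaf of the curve has no $H^1$. So a fibre of this map consists of \emph{all} modifications of $\mathcal P$ in the inverse cell. It is $v$-locally an affine space.

Now push $\mathcal A$ forward with compact supports to $\Div^1\times[*/T(\Q_\ell)]$. Up to a modulus character, the result is the complex of coinvariants that we wish to study. By the projection formula and base change, it is also a shift and Tate twist of a complex pulled back from $\Bun_T$, namely from the constant term of $\mathcal F$. The modulus character and the Tate twist are trivial because $\ell=1$ in $\Lambda$. Finally, by Lubin--Tate theory \cite[II.2.1, IX.6.4]{FS}, the map from $\Div^1\times[*/T(\Q_\ell)]$ to the relevant component $[*/T(\Q_\ell)]$ of $\Bun_T$ is induced by $(w,\tau)\mapsto\tau\,\lambda(\Art^{-1}w)$.
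\end{proof}

By \textbf{(CC2)} and \eqref{eq:weights} we have $H_Q=\bigoplus_{\lambda\in\Omega_v}H_{Q,\lambda}$ as a representation of $\cH\times W_v$. Here $H_{Q,\lambda}$ is $\Pi_Q$, with $w$ acting as $\lambda(\Art^{-1}w)$. The automorphism
\begin{equation}\label{eq:shear}
(g,\tau,w)\longmapsto\bigl(g,\tau\,\lambda(\Art^{-1}w),w\bigr)
\end{equation}
of $\cH\times W_v$ identifies $H_{Q,\lambda}$ with $\Pi_Q$ equipped with the trivial action of $W_v$.

A character $\nu\in X^*(T)$ gives a cocycle $(\tau,w)\mapsto\nu(\tau)$ on $T(\Q_\ell)\times W_v$ with values in $\overline\Q_\ell^\times$. Let $k(\nu)\in H^2(T(\Q_\ell)\times W_v,\Lambda(1))$ be its Kummer boundary. The groups $H^i(W_v,\Lambda(1))$ are free over $\Lambda$, so the K\"unneth formula applies. Up to a universal sign, the component of $k(\nu)$ of bidegree $(1,1)$ is the homomorphism
\begin{equation}\label{eq:kunneth}
T(\Q_\ell)\xrightarrow{\ \nu\ }\Q_\ell^\times\otimes\Lambda=H^1(W_v,\Lambda(1)).
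\end{equation}
One sees this by pulling back along homomorphisms $\Z\to T(\Q_\ell)$.

\begin{proposition}\label{prop:local}
Under the identification \eqref{eq:shear}, the $(\lambda,\lambda)$-entry of $c|_{\cH\times W_v}$ is cup product with $\pm k(\lambda^\sharp)+b$ for some $b\in H^2(W_v,\Lambda(1))$. The sign is independent of $v$ and $\lambda$.
\end{proposition}
\begin{proof}
For $\lambda\neq\lambda'$, the element $\lambda(\ell)-\lambda'(\ell)$ is a unit in the localization of $\Lambda[T_Q]$, because $\Frob_v$ has distinct eigenvalues on $\overline V$. By Lemma \ref{lem:congruence}, the spectral sequence of the filtration degenerates, and $C_{Q,\lambda}=H_{Q,\lambda}[-d]$.

By \textbf{(HT1)}, $c$ is induced by the action of $c_1(\mathcal L)$ on $\mathcal A$. It is therefore compatible with the filtration, and its $(\lambda,\lambda)$-entry is induced by $c_1(\mathcal L|_{\Fl_\lambda})$. The cell $\Fl_\lambda$ is the $B$-orbit of a $T$-fixed point. So the anticanonical bundle restricts on it to the constant line on which $B$ acts through $\pm\lambda^\sharp$, with a sign fixed by the conventions. Hence $c_1(\mathcal L|_{\Fl_\lambda})$ is the pullback of $\pm k(\lambda^\sharp)$ plus the Chern class of the Tate twist, and the latter comes from $W_v$. The automorphism \eqref{eq:shear} multiplies the cocycle defining $k(\lambda^\sharp)$ by a cocycle on $W_v$, so it only changes $b$.
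\end{proof}

\begin{remark}
For modular curves the proposition reflects a classical fact. On the ordinary locus modulo $\ell$, the Hodge bundle is the line bundle attached to the Igusa $\F_\ell^\times$-torsor.
\end{remark}

\subsection{A connection on completed homology}

Let $f:R_Q\to A$ be a local homomorphism with $A\in\CO$, and let $r$ be the corresponding lift. A continuous $\Lambda$-linear derivation $t:R_Q\to A$ has a class $[t]\in H^1(G_\Q,\ad r)$, represented by $g\mapsto t(r_Q(g))\,r(g)^{-1}$.

\begin{proposition}\label{prop:connection}
Suppose that $\chi_Q(T_Q)$ generates $R_Q$ topologically, and that $[t]$ restricts to zero at every $\ell\in S$. Then there is a continuous $\Lambda[G]$-linear map $\nabla:M_Q\to M(r)$ with
\[
\nabla(ax)=f(a)\nabla(x)+t(a)(x\otimes1)\qquad(a\in R_Q,\ x\in M_Q).
\]
\end{proposition}
\begin{proof}
Write $R=R_Q$, $\Pi=\Pi_Q$ and $V=V(r_Q)$. Let $\Pi_A=\Hom_R(A,\Pi)=M(r)^\vee$, and let $\iota:\Pi_A\to\Pi$ be evaluation at $1$.

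\emph{Step 1: the obstruction.} For $\xi\in\Hom(T_Q,A)$, define an extension of $\cH$-representations
\[
0\to\Pi\to X_\xi\to\Pi_A\to0
\]
by taking $X_\xi=\Pi\oplus\Pi_A$ as a representation of $G$, with $\tau(x,u)=(\tau x+\iota(\xi(\tau)\tau u),\tau u)$ for $\tau\in T_Q$. Put $\theta(\tau)=t(\chi_Q(\tau))/f(\chi_Q(\tau))$. If $u\mapsto(-s(u),u)$ is a splitting of $X_\theta$, then $s$ is $G$-equivariant and
\[
a\,s(u)-s(f(a)u)=\iota(t(a)u)
\]
for $a\in\chi_Q(T_Q)$. The set of $a$ satisfying this identity is a closed $\Lambda$-subalgebra, so it is all of $R$. We may then take $\nabla=s^\vee$. It remains to split $X_\theta$.

\emph{Step 2: reduction to finite type.} Consider complexes $P=[P_1\to P_0]$ in which each $P_i$ is a finite sum of compact inductions $\ind_K^GA$, with $K\subset G$ compact open. Let $T_Q$ act on $P$ through $f\circ\chi_Q$. The representation $\Pi_A$ is a filtered colimit of cokernels $H_0(P)$. By admissibility, each map $H_0(P)\to\Pi_A$ has only finitely many lifts to $X_\theta$. An inverse limit of nonempty finite sets is nonempty, so it suffices to show that each such map lifts.

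Fix $P\to\Pi_A$, and put $\cE^j=\Ext^j_\cH(P,\Pi)$. This is a finite $A$-module through $P$. The action of $R$ through $\Pi$ agrees with the action through $f$, because $T_Q$ is central in $\cH$ and generates $R$. Pulling back $X_\xi$ defines an $A$-linear map
\[
\partial:\Hom(T_Q,A)\to\cE^1 .
\]
For $\Lambda$-valued $\xi$, the class $\partial(\xi)$ is the cup product of $\xi$ with the map $P\to\Pi$. We must show that $\partial(\theta)=0$.

\emph{Step 3: a global class.} Let $I^\bullet$ be an injective resolution of $H_Q(1)$ over $\cH\times G_E$. Since $P$ is finitely generated, $\mathbf R=\Hom^\bullet_\cH(V\otimes_RP,I^\bullet)$ is a complex of discrete $G_E$-modules. Each $I^j$ is the filtered union of its invariants under open normal subgroups of $G_E$, and these are injective over $\cH$. The functors $\Ext^j_\cH(P,-)$ commute with filtered colimits, by Frobenius reciprocity. Hence
\[
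H^j(\mathbf R)=\Ext^j_\cH(V\otimes_RP,V\otimes_R\Pi(1))=\End_A(V(r))(1)\otimes_A\cE^j,
\]
with $G_E$ acting trivially on $\cE^j$.

The pullback of $c$ to $V\otimes_RP$ gives a class in $H^2(G_E,\mathbf R)$. By \textbf{(A1)} and d\'evissage, $H^0(G_E,H^2(\mathbf R))=0$. In the spectral sequence $H^i(G_E,H^j(\mathbf R))\Rightarrow H^{i+j}(G_E,\mathbf R)$, no differential arrives at $(i,j)=(1,1)$. Our class therefore determines an element
\[
\gamma\in H^1\bigl(G_E,\End_A(V(r))(1)\otimes_A\cE^1\bigr).
\]
Map $[t]$ to $H^1(G_E,\End_A(V(r)))$, and form $\operatorname{tr}([t]\cup\gamma)\in H^2(G_E,\cE^1(1))$. Let $\langle t,\gamma\rangle_v\in\cE^1$ be its local invariant at $v$. The reciprocity law for the Brauer group gives
\begin{equation}\label{eq:reciprocity}
\sum_v\langle t,\gamma\rangle_v=0.
\end{equation}

\emph{Step 4: the local terms.} The terms at infinite places vanish because $p$ is odd, and those above $S$ vanish by hypothesis. At a finite place outside $S\cup Q$, the class $\gamma$ is unramified by Lemma \ref{lem:unramified}. So is $[t]$, and again the term vanishes.

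Let $v\mid\ell$ with $\ell\in Q$. Differentiating \eqref{eq:weights} shows that $[t]$ is diagonal at $v$, with entries $\theta\circ\lambda\circ\Art^{-1}$. So only the diagonal entries
\[
\gamma_\lambda\in H^1(W_v,\cE^1(1))=\Q_\ell^\times\otimes\cE^1
\]
contribute. After applying \eqref{eq:shear}, the $(\lambda,\lambda)$-summand of $\mathbf R$ is $R\Hom_\cH(P,\Pi)(1)$, with $W_v$ acting trivially, and $\gamma_\lambda$ is the K\"unneth component of bidegree $(1,1)$. Let $u_1,u_2$ be a basis of $\Q_\ell^\times/p^m$, where $\Lambda=\cO/p^m$, and let $\kappa_1,\kappa_2$ be the dual basis. Proposition \ref{prop:local} and \eqref{eq:kunneth} give
\[
\gamma_\lambda=\pm\sum_ju_j\otimes\partial(\kappa_j\circ\lambda^\sharp).
\]
The local invariant of the cup product of $u\in\Q_\ell^\times$ with a character $\xi\circ\Art^{-1}$ is $\pm\xi(u)$. Thus
\[
\langle t,\gamma\rangle_v=\pm\sum_{\lambda\in\Omega_v}\sum_j\theta(\lambda(u_j))\,\partial(\kappa_j\circ\lambda^\sharp)=\pm\sum_{\lambda\in\Omega_v}\partial(\theta\circ\lambda\circ\lambda^\sharp),
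\]
and the sign is independent of $v$. Now sum over all $v$ above $Q$ and apply Lemma \ref{lem:index}. Equation \eqref{eq:reciprocity} becomes $n\,\partial(\theta)=0$, and we conclude by \textbf{(A3)}.
\end{proof}

\subsection{The abstract locality theorem}

\begin{theorem}\label{thm:abstract}
Assume that $\rbar$ is suitable and that \textbf{\emph{(CC1)}}--\textbf{\emph{(CC3)}} hold. Let $A\in\CO$, and let $I\subset A$ be an ideal with nilpotent divided powers. Let $r,r'$ be Taylor--Wiles lifts over $A$ which agree modulo $I$. Suppose that for each $\ell\in S$ their restrictions to $G_{\Q_\ell}$ are conjugate under $\ker(\widehat G(A)\to\widehat G(A/I))$. Then $M(r)\cong M(r')$ as topological $A[G]$-modules.
\end{theorem}
\begin{proof}
We first join $r$ to $r'$ by a family which is constant at $S$. Let $a_1,\dots,a_s$ generate $I$, choose $h\geq2$ with $I^{[h]}=0$, and put
\[
D=A\langle y_1,\dots,y_s\rangle/(y_i^{[j]}:1\le i\le s,\ j\geq h).
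\]
This is a truncated divided power algebra. The maps $y_i^{[j]}\mapsto0$ and $y_i^{[j]}\mapsto a_i^{[j]}$, for $j\geq1$, define a surjection $D\to D_0=A\times_{A/I}A$. The pair $r_0=(r,r')$ is a lift over $D_0$, unramified outside $S\cup Q$ for a set $Q$ of Taylor--Wiles primes equal to $1$ in $A$.

For $\ell\in S$, let $g_\ell\equiv1\bmod I$ conjugate $r|_{G_{\Q_\ell}}$ to $r'|_{G_{\Q_\ell}}$. Lift $(1,g_\ell)$ to $\widehat G(D)$, and let $\rho_\ell$ be the corresponding conjugate of $r|_{G_{\Q_\ell}}\otimes_AD$. For $\ell\in Q$, the restriction of $r_0$ is given by a pair of characters $(\chi,\chi')$. Let $p^m$ be the characteristic of $A$. As $T(\Q_\ell)/p^m$ is free, we can write $\log(\chi'/\chi)=\sum a_i\theta_i$ with $\theta_i\in\Hom(T(\Q_\ell),A)$. The character $\chi\prod_i\exp(y_i\theta_i)$ then gives a lift $\rho_\ell$ to $D$.

Lemma \ref{lem:lifting} now provides a Taylor--Wiles lift $\tilde r$ over $D$ which lifts $r_0$. At each $\ell\in S$ it is conjugate to a parameter defined over $A$. We claim that
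\[
M(\tilde r)\cong M(r)\otimes_AD .
\]
The theorem follows from this by specializing $y_i$ to $a_i$.

We remove the variables one at a time. Write $D=D'\langle y\rangle/J_h$, where $J_k$ is the ideal generated by the $y^{[j]}$ with $j\geq k$, and put $M=M(\tilde r)$. By induction on $s$, it suffices to show that $M\cong(M/J_1M)\otimes_{D'}D$.

Classify $\tilde r$ by a map $R_{Q'}\to D$, with $Q'$ as in Lemma \ref{lem:generation}. Its composite with $\partial_y:D\to D/J_{h-1}$ is a derivation whose class is trivial at $S$. Proposition \ref{prop:connection} gives a map $M_{Q'}\to M/J_{h-1}M$. By the Leibniz rule it extends to a $D'[G]$-linear map
\[
\nabla:M\to M/J_{h-1}M,\qquad\nabla(bx)=b\nabla(x)+\partial_y(b)x .
\]
The iterate $\nabla^j$ is defined with values in $M/J_{h-j}M$, and $y^{[j]}J_{h-j}=0$. So the formulas
\[
\alpha(x)=\sum_{j<h}(\nabla^jx\bmod J_1)\otimes y^{[j]},\qquad\beta(x)=\sum_{j<h}(-1)^jy^{[j]}\nabla^jx
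\]
define $G$-equivariant maps $\alpha:M\to(M/J_1M)\otimes_{D'}D$ and $\beta:M\to M$. The Leibniz rule shows that $\alpha$ is $D$-linear and that $\beta(bx)=b(0)\beta(x)$. Hence $\beta$ induces a $D$-linear map in the direction opposite to $\alpha$. Both composites are the identity modulo the nilpotent ideal $J_1$, so they are automorphisms. Thus $\alpha$ is an isomorphism.
\end{proof}

\begin{remark}
No flatness of $M_Q$ over $R_Q$ is needed. The theorem applies with $I=\m_A$ whenever $\m_A^p=0$. For example, the self-extension of $M(\rbar)$ attached to a class in $H^1(G_{\Q,S},\ad\rbar)$ depends only on the restrictions of that class at $S$.
\end{remark}

\section{Patched modules and Siegel threefolds}\label{sec:patching}

\subsection{Patching}

We use ultraproducts, as in \cite[\S9]{Sch} and \cite[\S4.3]{EL}. Let $\mathcal B$ be a complete noetherian local $\cO$-algebra with residue field $\F$. An \emph{approximate lift} $r_\bullet$ over $\mathcal B$ is a family of Taylor--Wiles lifts $r_i$ over $\mathcal B/\m_{\mathcal B}^{k_i}$, together with an ultrafilter $\mathcal U$ on the index set along which $k_i\to\infty$. Put
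\[
M(r_\bullet)=\varprojlim_{k,K}\ \prod\nolimits_{\mathcal U}\bigl(M(r_i)/\m_{\mathcal B}^k\bigr)_K,
\]
where $K$ runs over the compact open subgroups of $G$. For fixed $k$ and $K$, the modules in the ultraproduct have bounded finite cardinality. So $M(r_\bullet)$ is a compact $\mathcal B[G]$-module with special fibre $M(\rbar)$, and its formation commutes with passage to quotients of $\mathcal B$.

The \emph{patched module} $M_\infty$ attached to a Taylor--Wiles system $(Q_i)$ is an example. In that case $\mathcal B=R_\infty$ is the limit of the global deformation rings framed at $S$, and the $r_i$ are the truncated universal lifts.

Let $\rho=(\rho_\ell)_{\ell\in S}$ be a tuple of deformations of the $\rbar|_{G_{\Q_\ell}}$ to $\cO$. An approximate lift over $\cO$ \emph{lies above $\rho$} if each $r_i$ restricts to $\rho$ modulo $\varpi^{k_i}$. The fibre of $M_\infty$ at an $\cO$-point of $R_\infty$ above $\rho$ is $M(r_\bullet)$ for an approximate lift of this kind.

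\begin{theorem}\label{thm:patched}
Assume that $\rbar$ is suitable and that \textbf{\emph{(CC1)}}--\textbf{\emph{(CC3)}} hold. Approximate lifts above $\rho$ exist. Let $r_\bullet$ and $r'_\bullet$ be two of them.
\begin{enumerate}
\item[(1)] If $e<p-1$, then $M(r_\bullet)\cong M(r'_\bullet)$. Moreover $M(r_\bullet)/\varpi^k\cong M(r)$ for every Taylor--Wiles lift $r$ over $\cO/\varpi^k$ which restricts to $\rho$ modulo $\varpi^k$.
\item[(2)] If $M(\rbar)^\vee$ has finite length, then $M(r_\bullet)[1/p]\cong M(r'_\bullet)[1/p]$, for any $e$.
\end{enumerate}
\end{theorem}
\begin{proof}
Existence follows from Lemma \ref{lem:lifting} applied to $\cO/\varpi^k\to\F$.

(1) Apply Theorem \ref{thm:abstract} with $I=(\varpi)$. All the modules $M(r)$ in the statement are isomorphic to one module $M_k$. An ultrapower of a finite module is that module, so $M(r_\bullet)/\varpi^k\cong M_k\cong M(r'_\bullet)/\varpi^k$. For each $k$, the isomorphisms between the two outer terms form a nonempty profinite set. The inverse limit of these sets is nonempty.

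(2) Using a product ultrafilter, we may assume that the two families have the same index set. After decreasing the $k_i$, we may assume that $r_i$ and $r'_i$ are both defined over $\cO/\varpi^{k_i}$, and that their auxiliary primes are congruent to $1$ modulo $p^{k_i}$. Let $\mathcal B=\cO[[y]]$. The pair $(r_i,r_i')$ is a lift over the quotient of $\mathcal B/\m_{\mathcal B}^{k_i}$ given by $y\mapsto(0,\varpi)$. By Lemma \ref{lem:lifting} it lifts to $\mathcal B/\m_{\mathcal B}^{k_i}$, with constant deformation $\rho$ at $S$; the characters at the auxiliary primes lift by freeness.

We obtain a compact $\mathcal B[G]$-module $M$. Write $M_a$ for its fibre at $y=a\in\varpi\cO$. Then $M_0=M(r_\bullet)$ and $M_\varpi=M(r'_\bullet)$. Theorem \ref{thm:abstract} with $I=(p)$ shows that $M_a\cong M_b$ whenever $a\equiv b\bmod p$.

We use the following observation. Let $Z$ be a compact $\mathcal B[G]$-module whose special fibre is dual to an admissible representation. Let $U$ be a torsion-free compact $\cO[G]$-module with $(U/\varpi)^\vee$ of finite length. The functor $Y\mapsto\Hom_{\mathcal B[G]}(Z,U\otimes_\cO Y)$ on finite length $\mathcal B$-modules is left exact and has finite values. It is therefore represented by a finitely generated $\mathcal B$-module $Y(Z,U)$.

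Let $U$ be the torsion-free quotient of $M_0$. The ring $\mathcal B[1/p]$ is a principal ideal domain, so we can choose $a\equiv0\bmod p$ at which $Y(M,U)[1/p]$ is locally free. A multiple of the surjection $M_a\cong M_0\to U$ by a power of $p$ then extends to a map $M\to U\widehat\otimes\mathcal B$. Its cokernel $Z$ satisfies $Z_a[1/p]=0$.

The module $U[1/p]$ has finite length. Choose lattices $U_j$ in its irreducible constituents. Each $Y(Z,U_j)[1/p]$ vanishes at $a$, hence at all but finitely many points. Choose $b\equiv\varpi\bmod p$ outside these finite sets. Then $Z_b[1/p]$ is a quotient of $U[1/p]$ with no irreducible quotient, so it is zero. Thus $M_\varpi[1/p]\cong M_b[1/p]$ surjects onto $M_0[1/p]$. By symmetry there is also a surjection in the other direction. Since both modules have finite length, they are isomorphic.
\end{proof}

\subsection{Siegel threefolds}\label{sec:siegel}

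Now let $\sG=\PGSp_4$ and $p\geq7$, so that $E=F=\Q$ and $d=3$. Recall from \cite[\S7.5]{BCGP} that a subgroup $\Gamma\subset\Sp_4(\F)$ is \emph{enormous} if it satisfies three conditions: it is absolutely irreducible; $H^1(\Gamma,\mathfrak{sp}_4)=0$; and every simple submodule of $\mathfrak{sp}_4$ has a nonzero vector fixed by some element of $\Gamma$ with four distinct eigenvalues.

Like \cite{EL}, we use Arthur's multiplicity formula for $\GSp_4$, as established in \cite{GT} on the basis of Arthur's work. It enters only in the verification of the axioms below.

\begin{lemma}\label{lem:axioms}
Suppose that $\Gamma=\rbar(G_{\Q(\zeta_{p^\infty})})$ is enormous. Then $\rbar$ is suitable and \textbf{\emph{(CC1)}}--\textbf{\emph{(CC3)}} hold.
\end{lemma}
\begin{proof}
Condition \textbf{(A1)} follows from the absolute irreducibility of $\Gamma$. Condition \textbf{(A3)} holds because $n=3\cdot4/2=6$.

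For \textbf{(A2)}, note that $\mathfrak{sp}_4$ is self-dual. Let $x\in H^1(G_\Q,(\ad\rbar)(j))$ be nonzero, with $j\in\{0,1\}$. Take $m$ large, and let $F_m$ be the field cut out by $\rbar$ and $\zeta_{p^m}$. Since $H^0(\Gamma,\mathfrak{sp}_4)=H^1(\Gamma,\mathfrak{sp}_4)=0$, the span of $x(G_{F_m})$ is nonzero. It contains a nonzero vector fixed by some $\sigma\in\Gamma$ with distinct eigenvalues. As $\sigma$ is semisimple, some $g\in G_{\Q(\zeta_{p^m})}$ above $\sigma$ has $x(g)\notin(g-1)\mathfrak{sp}_4$. The Chebotarev density theorem gives the required primes.

For \textbf{(CC1)} we use the generic vanishing theorem of \cite{YZ} (see also \cite{HL}). Suppose that no root takes the value $\ell$ on the Satake parameter of $\m$ at a hyperspecial prime $\ell$. The theorem says that at every neat level, $H^i(\F)_\m=0$ for $i<3$ and $H^i_c(\F)_\m=0$ for $i>3$. Any Taylor--Wiles prime outside $\Sigma$ satisfies this hypothesis. The eigensystems in the boundary cohomology have reducible Galois representations, so $H^i_c(\F)_\m=H^i(\F)_\m$. The localized cohomology with coefficients in $\cO$ is thus torsion-free, cuspidal and concentrated in degree $3$.

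Since $\rbar$ is irreducible, only automorphic representations $\pi$ of general type contribute. By \cite{Wei,GT}, at level $K$ we have
\[
H^3(\overline L)_\m=\bigoplus_\pi\pi_f^K\otimes r_\pi ,
\]
where $r_\pi$ is the four-dimensional symplectic representation attached to $\pi$, and the sum is over those $\pi$ for which $r_\pi$ lifts $\rbar$. This set does not depend on $\Sigma$, which completes \textbf{(CC1)}.

The $r_\pi$ glue to a deformation of $\rbar$ over the reduced Hecke algebra, as in \cite[\S4.2]{EL}. The displayed formula says that rational cohomology is the tensor product of this deformation with a Hecke module. By \cite[Propositions 5.3 and 5.4]{Sch}, the same is true of the Galois-stable lattice $H^3(\cO)_\m$, functorially in the level. At $\ell\in Q$, the localized Jacquet module is a direct summand of the pro-$\ell$ Iwahori invariants, so $\Pi_Q$ is admissible. Local-global compatibility for $r_\pi$ at $\ell$ \cite{Mok} shows that $T(\Q_\ell)$ acts through $\chi_Q$ up to powers of $\ell$, and these are trivial in $\Lambda$. This proves \textbf{(CC2)}.

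Finally, concentration in one degree and the Hochschild--Serre spectral sequence identify $H^3$ at a given level with the invariants in $H^3$ at any deeper level. Axiom \textbf{(CC3)} then follows from the comparison between hyperspecial invariants and localized Iwahori invariants at Taylor--Wiles primes \cite[\S2.4.29]{BCGP}.
\end{proof}

\subsection{Locality for $\GSp_4(\Q_p)$}

\begin{theorem}\label{thm:main}
Let $p\geq7$. Let $\rbar:G_\Q\to\GSp_4(\F)$ occur in the completed cohomology of the Siegel threefold for $\PGSp_4$ of tame level $K^p$, and suppose that $\rbar(G_{\Q(\zeta_{p^\infty})})$ is enormous. If $e<p-1$, then for every tuple $\rho$ of local deformations at $S$ there is a compact $\cO[G]$-module $M(\rho)$ with properties (1)--(3) of the introduction. If $\Pi(\rbar)$ has finite length, then (2) and (3) hold for every $e$ after inverting $p$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:axioms}, Theorem \ref{thm:patched} applies. Set $M(\rho)=M(r_\bullet)$ for any approximate lift $r_\bullet$ above $\rho$. Property (3) is then immediate.

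Since $\rbar$ is absolutely irreducible, the completed group algebra of $G_\Q$ surjects onto $\End_{R_\emptyset}(V(r_\emptyset))$. By \textbf{(CC2)} and Morita equivalence, $\Pi(r)=\Hom_{R_\emptyset}(A,\Pi_\emptyset)=M(r)^\vee$ for every lift $r$ over $A\in\CO$ which is unramified outside $S$. This gives (1).

For (2), the reductions of $r$ form an approximate lift above $\rho$. Its module is $\varprojlim_kM(r\bmod\varpi^k)$, and the continuous $\cO$-dual of this limit is $\Hom_{\cO[G_\Q]}(r,\widetilde H^3(\cO)_\m)$. Theorem \ref{thm:patched} identifies the limit with $M(\rho)$, integrally if $e<p-1$ and rationally if $\Pi(\rbar)$ has finite length.
\end{proof}

\begin{thebibliography}{LLHMPQ}
\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee, V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).
\bibitem[BD]{BD} C. Breuil, F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'ENS 47 (2014).
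\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc. (2025).
\bibitem[BHK+]{BHK} C. Breuil, F. Herzig, Y. Hu, K. Kozio\l, S. Morra, B. Schraen, S. W. Shin, \emph{To be or not to be local}, arXiv:2606.28818.
\bibitem[BP]{BP} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[CEG+]{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem[CEG+2]{CEG2} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, S. W. Shin, \emph{Patching and the $p$-adic Langlands program for $\GL_2(\Q_p)$}, Compos. Math. 154 (2018).
\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
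\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[DL]{DL} A. Dotto, D. Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compos. Math. 157 (2021).
\bibitem[EGS]{EGS} M. Emerton, T. Gee, D. Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).
\bibitem[EL]{EL} J. Enns, H. Lee, \emph{Mod $p$ local-global compatibility for $\GSp_4(\Q_p)$ in the ordinary case}, arXiv:2112.12256.
\bibitem[Eme]{Eme} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer (1990).
\bibitem[Fla]{Fla} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
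\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GHW]{GHW} D. Gulotta, D. Hansen, J. Weinstein, \emph{An enhanced six-functor formalism for diamonds and v-stacks}, arXiv:2202.12467.
\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, \emph{Proof of the geometric Langlands conjecture V: the multiplicity one theorem}, arXiv:2409.09856.
\bibitem[GT]{GT} T. Gee, O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[HHS]{HHS} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HL]{HL} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.
\bibitem[HV]{HV} M. Harris, A. Venkatesh, \emph{Derived Hecke algebra for weight one forms}, Exp. Math. 28 (2019).
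\bibitem[Kis]{Kis} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[KM]{KM} W. Kim, K. Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016).
\bibitem[LLHMPQ]{LLHMPQ} D. Le, B. V. Le Hung, S. Morra, C. Park, Z. Qian, \emph{Moduli of Fontaine--Laffaille representations and a mod-$p$ local-global compatibility result}, arXiv:2109.02720.
\bibitem[Mok]{Mok} C. P. Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).
\bibitem[Ram]{Ram} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).
\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Sch]{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
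\bibitem[Ven]{Ven} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
\bibitem[Wei]{Wei} R. Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque 302 (2005).
\bibitem[YZ]{YZ} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\end{thebibliography}
\end{document}
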